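# Existence of a Bose glass and absence of Bose–Einstein condensation in the interacting Aubry–André model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Bose–Hubbard model on $\mathbb Z^d$, $d\ge1$, in a quasi-periodic potential, at zero temperature and fixed density. For every repulsive coupling and small hopping, we prove that the ground state is a Bose glass for all densities outside a set whose measure tends to zero with the hopping. The one-particle density matrix decays exponentially and no one-particle state is macroscopically occupied, although the system is gapless and compressible. This holds for every phase of the potential. The proof combines a bound on the occupation of localized states with a resolvent inequality for the interacting Green function and an induction on scales.

## 1. Introduction

An inhomogeneous potential and a repulsive interaction act on a Bose gas in opposite ways. The potential localizes the one-particle states, while the repulsion spreads the particles over many of them. Fisher, Weichman, Grinstein and Fisher [FWGF89] predicted that the outcome can be a *Bose glass*. This phase has no long-range coherence, but unlike a Mott insulator it is gapless and compressible.

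Many experiments on this phase use a quasi-periodic potential rather than a random one [Fal07, DEr14, Yu24]. The standard model is the Bose–Hubbard model in the potential of Aubry and André [AA80], whose phase diagram has been computed numerically in one dimension [Ros08, Rou08]. Without interaction, localization at small hopping is classical [Sin87, FSW90, CD93, Jit99], and two interacting particles are treated in [BK19].

Much less is known at positive density. Gapped Mott phases of lattice bosons were constructed in [ALSSY04, FFU06]. In one dimension, hard-core bosons reduce to free fermions, and one-particle localization then implies decay of correlations [KP90, SiW16, SeW16]. Quantum Ising models in aperiodic fields are treated in [JK93, Mav16] by comparison with percolation. The result closest to ours is due to Mastropietro [Mas15, Mas17], who proved ground state localization for weakly interacting fermions in the Aubry–André chain under Diophantine conditions. We know of no proof of a Bose glass in the Aubry–André model at finite coupling, or in more than one dimension.

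A related question is studied by Boccato, Kerner, Pechmann and Spitzer [BKPS26]. For the Kac–Luttinger model, they exclude condensation into a localized state by comparing its interaction energy with the energy of a trial state. That argument leaves open condensation into a state spread over many wells. We use a local energy comparison, similar in spirit to theirs, on all length scales. It shows that each well has at most one particle number threshold close to the chemical potential, and this lets us rule out coherence between the wells.

The paper is organized as follows. Sections 2 and 3 introduce the model and its Green functions. In Section 4 we prove Theorem 2, which limits the occupation of localized states. Section 5 shows that the interacting Green function obeys the second resolvent identity as an inequality. In Section 6 we derive exponential decay for most chemical potentials (Theorem 8). In Section 7 we pass to fixed density and obtain the Bose glass (Theorem 9). Section 8 discusses the results and their limits.

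## 2. The interacting Aubry–André model

Let $\mathbb T=\mathbb R/\mathbb Z$, and let $\|\cdot\|$ denote the distance to $0$ on $\mathbb T$. For $x\in\mathbb Z^d$, let $|x|$ be the maximum norm and $Q_L(x)=\{y:|y-x|\le L\}$, with $Q_L=Q_L(0)$. We write $x\sim y$ for nearest neighbours.

We fix a coupling $U>0$ and a real-analytic function $v:\mathbb T\to\mathbb R$ with no period smaller than $1$. We also fix a Diophantine frequency $\alpha\in\mathbb R^d$, meaning that for some $c_\alpha,\sigma>0$,
$$\|x\cdot\alpha\|\ge c_\alpha|x|^{-\sigma}\qquad(x\in\mathbb Z^d\setminus\{0\}).\tag{1}$$
For a finite connected set $\Lambda\subset\mathbb Z^d$, a phase $\theta\in\mathbb T$ and $0<t\le1$, the Hamiltonian on the bosonic Fock space over $\ell^2(\Lambda)$ is
$$H_\Lambda^\theta=-t\sum_{x\sim y}a_x^*a_y+\sum_x v(\theta+x\cdot\alpha)\,n_x+\frac U2\sum_xn_x(n_x-1).\tag{2}$$
Here $n_x=a_x^*a_x$, and the first sum runs over ordered pairs in $\Lambda$. Physically, the three terms describe tunnelling in an optical lattice, a second incommensurate lattice, and on-site repulsion. In the thermodynamic limit we take $\Lambda=Q_\ell$ and $N/|\Lambda|\to\rho$, with $t$ and $U$ fixed.

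**Remark 1.** Constants $c,C>0$ may depend on $d,U,v,\alpha$ and on a bounded range for the chemical potential $\mu$. Unless we say otherwise, they do not depend on $\Lambda,\theta,t$ or $N$.

## 3. Preliminaries

It is convenient to allow a general real symmetric matrix $h$ on $\Lambda$ with $h(x,y)\le0$ for $x\ne y$. We set
$$H=\sum_{x,y}h(x,y)a_x^*a_y+\frac U2\sum_xn_x(n_x-1),\qquad K=H-\mu\sum_xn_x .$$
Let $E_N$ be the lowest $N$-particle eigenvalue of $H$. The numbers $\mu_N=E_N-E_{N-1}$, $N\ge1$, are the *addition energies*, and we put $\mu_0=-\infty$. We denote the set of addition energies by $\Sigma(\Lambda)$, or by $\Sigma(\Lambda,\theta)$ to display the phase.

Suppose that the hopping connects $\Lambda$. By the Perron–Frobenius theorem there is a unique normalized positive $N$-particle ground state $\Psi_N$, and it depends analytically on the diagonal of $h$. Define
$$\gamma_N(x,y)=\langle\Psi_N,a_y^*a_x\Psi_N\rangle,\qquad \varphi_N(x)=\langle\Psi_{N-1},a_x\Psi_N\rangle>0,$$
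$$\delta_N(x)=\gamma_N(x,x)-\gamma_{N-1}(x,x).$$
The largest occupation number of a one-particle state is the operator norm $\|\gamma_N\|$. Note that $\sum_x\delta_N(x)=1$, and that $\delta_N(x)$ is the derivative of $\mu_N$ with respect to $h(x,x)$.

We show in Lemma 4 that $\mu_N\le\mu_{N+1}$. Hence $\Psi_N$ is a ground state of $K$ exactly when $\mu_N\le\mu\le\mu_{N+1}$. In that case, with $K_0=\min\operatorname{spec}K$, the *Green function* is
$$G_\Lambda(x,y;\tau)=\begin{cases}\langle\Psi_N,a_xe^{-\tau(K-K_0)}a_y^*\Psi_N\rangle,&\tau>0,\\ \langle\Psi_N,a_y^*e^{-|\tau|(K-K_0)}a_x\Psi_N\rangle,&\tau<0.\end{cases}$$
It is non-negative and symmetric in $x,y$, and $G_\Lambda(x,y;0-)=\gamma_N(x,y)$. For $\mu\notin\Sigma(\Lambda)$ we set
$$g_\Lambda(x,y)=\int_{\mathbb R}G_\Lambda(x,y;\tau)\,d\tau .$$

We also need the thermal Green function
$$G^\beta(x,y;\tau)=\frac{\operatorname{tr}\big(e^{-(\beta-\tau)K}a_xe^{-\tau K}a_y^*\big)}{\operatorname{tr}e^{-\beta K}},\qquad0<\tau<\beta,$$
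extended $\beta$-periodically in $\tau$. If $\mu\notin\Sigma(\Lambda)$, then $K$ has a unique ground state and a gap. An eigenfunction expansion then shows that $G^\beta\to G_\Lambda$ as $\beta\to\infty$. It also gives a bound on $|\tau|\le\beta/2$ that decays exponentially in $|\tau|$, uniformly in $\beta\ge1$.

## 4. A first result: Limited occupation of localized states

This section contains a local energy comparison, similar in spirit to the one in [BKPS26]. Part (i) excludes condensation into a localized state. Part (ii) says that a site which is about to accept one more particle will not accept two.

**Theorem 2 (Limited occupation).** *Let $\langle\cdot\rangle$ be the expectation in a ground state of $K$ for the model (2), and write $v_x=v(\theta+x\cdot\alpha)$.*

*(i) There is a constant $C_0$ such that $\langle n_x\rangle\le C_0$ for all $x$. In particular, a one-particle state supported on $s$ sites has occupation number at most $C_0s$.*

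*(ii) If $|v_x+Un-\mu|\le U/2$ for some $n\in\mathbb N_0$, then*
$$n-Ct\le\langle n_x\rangle\le n+1+Ct.$$

*Proof.* (i) Choose $x$ so that $\bar n=\langle n_x\rangle$ is maximal. In a ground state, $\langle a_x^*[K,a_x]\rangle\ge0$. Computing the commutator gives
$$U\langle n_x(n_x-1)\rangle\le(\mu-v_x)\bar n+t\sum_{y\sim x}\langle a_x^*a_y\rangle\le(|\mu|+\|v\|_\infty+2d)\,\bar n .$$
The left side is at least $U\bar n(\bar n-1)$, so $\bar n$ is bounded.

(ii) Let $e(j)=(v_x-\mu)j+\frac U2j(j-1)$. As a trial state, take the reduced state on $\Lambda\setminus\{x\}$ tensored with a number state at $x$ that minimizes $e$. The hopping terms at $x$ have expectation zero in the trial state. By (i), they have expectation at least $-Ct$ in the ground state. Therefore
$$\langle e(n_x)\rangle-\min e\le Ct.$$
Since $e(j+1)-e(j)=v_x+Uj-\mu$, the hypothesis gives $e(j)-\min e\ge\frac U2\operatorname{dist}(j,\{n,n+1\})$. The claim follows. ∎

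On the sectors with $N\pm1$ particles, $K-K_0$ is at least $\operatorname{dist}(\mu,\Sigma(\Lambda))$. Theorem 2(i) therefore yields
$$G_\Lambda(x,y;\tau)\le C,\qquad g_\Lambda(x,y)\le\frac C{\operatorname{dist}(\mu,\Sigma(\Lambda))}.\tag{3}$$
These bounds also hold after a small perturbation of the potential.

## 5. Auxiliary results

In this section we derive the resolvent inequality and its consequences. They are analogues of the Simon–Lieb inequality for ferromagnets [Sim80, Lie80]. Switching along alternating paths is a standard technique for matchings, see [KRS96], and matchings were used to represent quantum ferromagnets in [BG17]. Our replacement of a site by many hard-core copies is in the spirit of [SG73].

For a non-negative square matrix $A$ with positive permanent, let
$$\mathcal G_A(a,b)=\frac{\operatorname{per}(A\text{ without row }b\text{ and column }a)}{\operatorname{per}A}.$$

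**Lemma 3.** *For two such matrices $A,A'$ of the same size,*
$$|\mathcal G_{A'}(a,b)-\mathcal G_A(a,b)|\le\sum_{u,w}\mathcal G_A(a,u)\,|A'(u,w)-A(u,w)|\,\mathcal G_{A'}(w,b).$$

*Proof.* Join row $u$ to column $w$ by two edges. The *common* edge has weight $\min\{A(u,w),A'(u,w)\}$. The *private* edge has weight $|A'(u,w)-A(u,w)|$ and belongs to the matrix with the larger entry. A permanent is then the total weight of the perfect matchings that use common edges and private edges of that matrix.

Consider a perfect matching $\pi$ for $A$, and a matching $\pi'$ for $A'$ that misses exactly column $a$ and row $b$. Starting at column $a$, follow edges of $\pi$ and $\pi'$ alternately. This path ends at row $b$. There are two cases.

- If all its edges are common, exchange them between $\pi$ and $\pi'$. The first matching now misses column $a$ and row $b$, and the second is perfect.
- Otherwise, let $(u,w)$ be its first private edge. Exchange the preceding edges and delete $(u,w)$. Whichever matching contained that edge, the first matching now misses column $a$ and row $u$, and the second misses column $w$ and row $b$.

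Apart from the deleted edge, the total weight is unchanged. The operation is injective once the deleted edge is specified, because the exchanged edges form the maximal alternating path from column $a$ in the new pair.

Summing over all pairs and dividing by $\operatorname{per}A\operatorname{per}A'$ gives the bound for $\mathcal G_{A'}-\mathcal G_A$. For the opposite sign, transpose both matrices and interchange their roles. ∎

**Lemma 4 (Resolvent inequality and convexity).** *Let $h,h'$ be as in Section 3.*

*(i) Their thermal Green functions satisfy, for $0<\tau<\beta$,*
$$|G'^\beta(x,y;\tau)-G^\beta(x,y;\tau)|\le\sum_{u,w}|h'(u,w)-h(u,w)|\int_0^\beta G^\beta(x,u;\tau-s)\,G'^\beta(w,y;s)\,ds.$$

*(ii) The addition energies are non-decreasing in $N$.*

*Proof.* Absorb $\mu$ into $h$. Let $M$ be a large integer and $\varepsilon=1/(MU)$. The matrix $\mathsf k=1-\varepsilon h$ is positive definite and has non-negative entries.

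Replace every site by $M$ copies, using the isometry $\iota\delta_x=M^{-1/2}\sum_{i=1}^M\delta_{(x,i)}$. Let $\Gamma$ denote second quantization, and let $P$ project onto configurations with at most one particle per copy. Then
$$\Pi:=\Gamma(\iota)^*P\,\Gamma(\iota)=\prod_x\prod_{j=0}^{n_x-1}\Big(1-\frac jM\Big).$$
On each $N$-particle sector, $\Pi\Gamma(\mathsf k)=1-\varepsilon H+O(\varepsilon^2)$. Moreover, $1-j/M\le e^{-j\varepsilon U}$ implies
$$\|\Pi\Gamma(\mathsf k)\|\le e^{\varepsilon(C_\Lambda N-c_\Lambda N^2)}\quad\text{on the }N\text{-particle sector},\tag{4}$$
with constants independent of $M$ and $N$.

(i) Let $\mathsf m=\lfloor\beta/\varepsilon\rfloor$. Define a matrix $A$ on $\Lambda\times\{1,\dots,M\}\times\mathbb Z_{\mathsf m}$ with ones on the diagonal, with
$$A\big((x,i,s+1),(y,j,s)\big)=\mathsf k(x,y)/M,$$
and with all other entries zero. The matrix elements of $\Gamma(\iota\mathsf k\iota^*)$ between hard-core configurations are permanents. Summing over the occupied set in each time slice therefore gives
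$$\operatorname{per}A=\operatorname{tr}(\Pi\Gamma(\mathsf k))^{\mathsf m}.$$

Take $b=(y,j,0)$ and $a=(x,i,\mathsf l)$ with $0<\mathsf l<\mathsf m$. Deleting row $b$ replaces $P$ in slice $0$ by $Pa^*_{(y,j)}$. Deleting column $a$ replaces $P$ in slice $\mathsf l$ by $a_{(x,i)}P$. By symmetry among the copies, compressing these operators with $\Gamma(\iota)$ gives $M^{-1/2}\Pi a_y^*$ and $M^{-1/2}a_x\Pi$. Hence
$$M\mathcal G_A(a,b)=\frac{\operatorname{tr}\big[\Gamma(\mathsf k)(\Pi\Gamma(\mathsf k))^{\mathsf m-\mathsf l-1}a_x(\Pi\Gamma(\mathsf k))^{\mathsf l}\,\Pi a_y^*\big]}{\operatorname{tr}(\Pi\Gamma(\mathsf k))^{\mathsf m}}.$$
As $M\to\infty$ and $\varepsilon\mathsf l\to\tau$, this converges to $G^\beta(x,y;\tau)$ by the Lie product formula in each sector. By (4), we may sum over the sectors, and the expression is bounded uniformly in $M$ and $\mathsf l$.

Define $A'$ in the same way from $h'$, but keep $\mathsf k$ on the step leaving slice $0$ and on the step entering slice $\mathsf l$. These two steps do not affect the limit. They ensure that in Lemma 3 only Green functions between different slices occur. Multiply the inequality of Lemma 3 by $M$. Its right side becomes a Riemann sum, and dominated convergence gives (i).

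(ii) Fix $M$ and use the slices $0,\dots,\mathsf m$ without periodicity. Keep the columns of slices $0,\dots,\mathsf m-1$, the rows of slices $1,\dots,\mathsf m$, and the diagonal entries of the inner slices. Let $Y_N$ be the total weight of matchings that cover all inner rows and columns and exactly $N$ columns of slice $0$.

Then $Y_N$ is the sum of all $N$-particle entries of $(P\Gamma(\iota\mathsf k\iota^*)P)^{\mathsf m}$. So $Y_N^{1/\mathsf m}$ converges to the largest $N$-particle eigenvalue $\lambda_N$ of $\Pi\Gamma(\mathsf k)$.

A matching counted by $Y_{N+1}$ has two more edges than one counted by $Y_{N-1}$. Their union thus contains an alternating path, with both ends in the outer slices, that has one more edge from the first matching. Exchanging along this path gives two matchings counted by $Y_N$. The original pair can be recovered from an endpoint of the path. Hence
$$Y_{N+1}Y_{N-1}\le2M|\Lambda|\,Y_N^2,$$
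and so $\lambda_{N+1}\lambda_{N-1}\le\lambda_N^2$. Finally, $-\varepsilon^{-1}\ln\lambda_N\to E_N$ as $M\to\infty$. ∎

We return to the model (2). For a connected set $D$ with $\mu\notin\Sigma(D)$, and for $x\in D$ and $w\notin D$, put
$$W_D(x,w)=t\sum_{u\in D,\ u\sim w}g_D(x,u).$$
We set $G_D(x,y;\tau)=0$ for $y\notin D$.

**Corollary 5.** *Let $D\subset\Lambda$ be connected, $\mu\notin\Sigma(D)$ and $x\in D$. The sums below run over $w\in\Lambda\setminus D$.*

*(i) For every ground state $\Psi_N$ of $K$ on $\Lambda$,*
$$|G_\Lambda(x,y;\tau)-G_D(x,y;\tau)|\le\sum_wW_D(x,w)\sup_sG_\Lambda(w,y;s).$$

*(ii) If $\mu\notin\Sigma(\Lambda)$ and $y\notin D$, then $g_\Lambda(x,y)\le\sum_wW_D(x,w)\,g_\Lambda(w,y)$.*

*(iii) If $\mu=\mu_N(\Lambda)$, then $\varphi_N(x)\le\sum_wW_D(x,w)\,\varphi_N(w)$.*

*Furthermore, without reference to $D$:*

*(iv) $|\delta_N(x)|\le\varphi_N(x)^2$ for all $N\ge1$ and $x\in\Lambda$.*

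*Proof.* The difference $\mu_{N+1}-\mu_N$ is analytic in the potential. It tends to $U$ when the potential at one site tends to $-\infty$. So an arbitrarily small perturbation of the potential makes all addition energies distinct.

Suppose first that $\mu_N<\mu<\mu_{N+1}$. Apply Lemma 4(i), with $h'$ the matrix on $\Lambda$ and with $h$ obtained by removing the bonds between $D$ and $\Lambda\setminus D$. Letting $\beta\to\infty$ gives
$$|G_\Lambda(x,y;\tau)-G_D(x,y;\tau)|\le t\sum_{\substack{u\in D,\ w\in\Lambda\setminus D\\u\sim w}}\int_{\mathbb R}G_D(x,u;s)\,G_\Lambda(w,y;\tau-s)\,ds.\tag{5}$$
We can perturb the potential and $\mu$ and pass to the limit, since $G_\Lambda$ is bounded and $G_D$ decays exponentially in time. Thus (5) holds whenever $\mu_N\le\mu\le\mu_{N+1}$.

Now (i) is immediate, and (ii) follows by integrating over $\tau$. For (iii), use the state $\Psi_{N-1}$ and let $\tau\to\infty$. Then $G_\Lambda(x,y;\tau)\to\varphi_N(x)\varphi_N(y)$, and we divide by $\varphi_N(y)$.

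For (iv), continuity allows us to assume that the addition energies are distinct. We may also assume $\delta_N(x)\neq0$. On either side of $\mu_N$,
$$g_\Lambda(x,x)=\frac{\varphi_N(x)^2}{|\mu-\mu_N|}+O(1)\qquad(\mu\to\mu_N).\tag{6}$$
Add a small number $s\ne0$ to $h(x,x)$, and mark the perturbed quantities by a prime. Lemma 4(i), integrated over $\tau$ and taken at $\beta\to\infty$, gives
$$g'_\Lambda(x,x)\le g_\Lambda(x,x)+|s|\,g_\Lambda(x,x)\,g'_\Lambda(x,x).$$
Let $\mu\to\mu_N'$. Then $g'_\Lambda(x,x)\to\infty$, so $|s|\,g_\Lambda(x,x)\ge1$ at $\mu=\mu'_N$. Insert $\mu_N'=\mu_N+s\delta_N(x)+O(s^2)$ into (6) and let $s\to0$. ∎

These inequalities are used through a maximum principle. At given $(\theta,\mu)$, we call $x$ *$m$-good in $\Lambda$* if there is a connected set $D$ with $x\in D\subset\Lambda$ such that
$$\mu\notin\Sigma(D),\qquad\sum_{w\in\mathbb Z^d\setminus D}W_D(x,w)\,e^{m|w-x|}\le\tfrac12 .$$
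We call $D$ a *good set* of $x$. A connected set is *$m$-insulating* if each of its sites is $m$-good in it.

**Lemma 6.** *Let $f\ge0$ be a function on $\Lambda$, and let $S\subset\Lambda$. Suppose that every $z\in\Lambda\setminus S$ is $m$-good in $\Lambda$, with a good set $D$ for which $f(z)\le\sum_{w\in\Lambda\setminus D}W_D(z,w)f(w)$. Then*
$$f(y)\le\max_{z\in S}f(z)\,e^{-m|y-z|}\qquad(y\in\Lambda).$$
*If $S$ is empty, then $f=0$.*

*Proof.* Put $F(z)=f(z)e^{-m|y-z|}$. For $z\notin S$ we have $F(z)\le\frac12\max F$. So a positive maximum of $F$ is attained in $S$. ∎

Applied to $\varphi_N$ with $S=\emptyset$, Lemma 6 shows that $\mu$ is not an addition energy of an insulating set.

Lastly, we collect the facts that we need about the thermodynamic limit.

**Lemma 7.** *The pressure $p_t(\mu)=-\lim_{\ell\to\infty}K_0(Q_\ell)/|Q_\ell|$ exists, is convex, and does not depend on $\theta$. Let $\nu_t=p_t''$, a positive measure, and let*
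$$\mu_t(\rho)=\inf\{\mu:p_t'(\mu+)\ge\rho\}\qquad(\rho>0).$$

*(i) For every Borel set $A$, we have $\nu_t(A)=|\{\rho>0:\mu_t(\rho)\in A\}|$.*

*(ii) As $t\to0$, the distribution function of $\nu_t$ converges to the continuous function*
$$p_0'(\mu)=\sum_{n\ge0}|\{\theta:v(\theta)+Un<\mu\}|.$$

*(iii) If $\mu_t$ is continuous at $\rho$ and $N/|Q_\ell|\to\rho$, then $\mu_N(Q_\ell)$ and $\mu_{N+1}(Q_\ell)$ converge to $\mu_t(\rho)$.*

*Proof.* By Theorem 2(i), removing bonds changes $K_0$ by at most $Ct$ per bond. Cut $Q_\ell$ into cubes of side $L$. The energy of such a cube is continuous in its phase, and the phases are equidistributed by (1). Letting $\ell\to\infty$ and then $L\to\infty$ shows that $p_t$ exists and is independent of $\theta$. The choice $L=1$ gives $|p_t-p_0|\le Ct$.

Statement (i) holds because $\mu_t$ is the generalized inverse of $p_t'$, and $p_t$ vanishes for very negative $\mu$. Statement (ii) follows from convexity, since the level sets of $v$ are finite.

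Convexity also shows that all limit points of the ground state density at chemical potential $\mu$ lie in $[p_t'(\mu-),p_t'(\mu+)]$. Apply this on both sides of $\mu_t(\rho)$ and use Lemma 4(ii). This gives (iii). ∎

## 6. Main results I: Exponential decay of correlations

A *resonance* at $\mu$ is a pair $(\theta,n)\in\mathbb T\times\mathbb N_0$ with $v(\theta)+Un=\mu$. We call $\mu$ *regular* if the slopes $v'(\theta)$ at its resonances are non-zero and pairwise different.

All but countably many $\mu$ are regular. Indeed, away from the critical values of the functions $v+Un$, the resonances $(\theta_i(\mu),n_i)$ are analytic in $\mu$. If two slopes agreed identically, then $\theta_j(\mu)-\theta_i(\mu)$ would be a constant $c$. This would give $v(\theta+c)-v(\theta)=U(n_i-n_j)$ for all $\theta$. Integration over $\mathbb T$ yields $n_i=n_j$, so $c$ is a period of $v$ and the two resonances coincide.

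**Theorem 8 (Exponential decay).** *Let $\mu_*$ be regular and have at least one resonance. There is a compact interval $I$, centred at $\mu_*$, with the following property. For every $\epsilon>0$ and all sufficiently small $t$, there is a closed set $\mathcal M\subset I$ with*
$$|I\setminus\mathcal M|+\nu_t(I\setminus\mathcal M)\le\epsilon$$
*such that the following holds. Let $\mu\in\mathcal M$ and $\theta\in\mathbb T$, and let $\Psi_N$ be a ground state of $K$ on $\Lambda$. If $R=|x-y|$ and $Q_R(x)\cup Q_R(y)\subset\Lambda$, then*
$$\gamma_N(x,y)\le C_\epsilon\,e^{-|x-y|}.\tag{7}$$
*For given $R$, the bound remains valid for all chemical potentials in a neighbourhood of $\mu$ that does not depend on $\Lambda,\theta,x$ or $y$.*

The induction follows the pattern of the one-particle arguments in [Sin87, FSW90]. Addition energies play the role of eigenvalues, and $\varphi_N$ plays the role of an eigenfunction.

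*Proof.* Let $(\theta_i,n_i)$, $1\le i\le q$, be the resonances at $\mu_*$, and put $s_i=v'(\theta_i)$. Choose $\kappa>0$ so small that the following holds whenever $|\tilde s_i-s_i|\le\kappa$ for all $i$. First, $|\tilde s_i|\ge|s_i|/2$. Second, for $i\neq j$ the difference $1/\tilde s_i-1/\tilde s_j$ has a fixed sign and modulus at least $\kappa$.

Next choose disjoint open arcs $T_i$ centred at $\theta_i$, and $\eta>0$, such that for $|\mu-\mu_*|\le2\eta$:

- on $T_i$ we have $|v'(\theta)-s_i|\le\kappa/2$ and $|v(\theta)+Un_i-\mu|\le U/2$;
- the resonances at $\mu$ are $(\theta_i(\mu),n_i)$, with $\theta_i(\mu)$ in the middle half of $T_i$.

Outside these arcs, $|v(\theta)+Un-\mu|\ge c$ for all $n$. Put $I=[\mu_*-\eta,\mu_*+\eta]$ and $b=1+4/\min_i|s_i|$. Fix $m_*\ge3$ with
$$C_0\sum_{z\ne0}e^{-2m_*|z|}\le\min\Big\{\frac14,\ \frac\kappa{4\|v'\|_\infty}\Big\}.\tag{8}$$
Our scales are
$$L_{k+1}=L_k^2,\qquad r_k=e^{-\sqrt{L_k}},\qquad m_0=m_*+1,\qquad m_{k+1}=m_k-L_k^{-1/2}.$$
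We take the integer $L_0$ large, so that in particular $m_k\ge m_*$ for all $k$. We then take $t$ small depending on $L_0$. Constants $C$ may depend on $\mu_*$, but not on $L_0$ or $k$.

**Part I: The induction.** We construct intervals $J\subset I$ of generation $k$, with centre $\mu_J$ and length between $r_k/2$ and $r_k$. Each carries a set of phases $\Theta_J=\{\theta_1^J,\dots,\theta_q^J\}$ and has the following property.

> $(A_k)$ If $r_k\le\varrho\le\sqrt{r_k}$ and $\operatorname{dist}(\bar\theta,\Theta_J)\ge b\varrho$, there is a set $D$ with $0\in D\subset Q_{2L_k}$ that is $m_k$-insulating for all $(\theta,\mu)$ with $\|\theta-\bar\theta\|\le\varrho$ and $|\mu-\mu_J|\le\varrho$.

We *keep* $J$ if it also satisfies the following condition, and we *discard* it otherwise.

> $(B_k)$ $\|\theta_i^J+x\cdot\alpha-\theta_j^J\|\ge b\sqrt{r_k}$ for all $i,j$ and all $0<|x|\le40L_{k+1}$.

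The intervals of generation $0$ subdivide $I$, and we take $\theta_i^J=\theta_i(\mu_J)$. In the situation of $(A_0)$, the choice of $b$ gives $|v(\theta)+Un-\mu|\ge r_0$ for all $n$. By (3), $W_{\{0\}}(0,w)\le Ct/r_0$. So $D=\{0\}$ is $m_0$-insulating for small $t$.

Now let $J$ be a kept interval of generation $k$, and fix $i$. We proceed in four steps.

*Step 1: A block around the resonant site.* For $0<|x|\le L_{k+1}$, condition $(B_k)$ allows us to apply $(A_k)$ with $\bar\theta=\theta_i^J+x\cdot\alpha$ and $\varrho=\sqrt{r_k}$. After translation we obtain sets $D_x$ with $x\in D_x\subset Q_{2L_k}(x)$. They are $m_k$-insulating throughout the square
$$\mathcal R=\{(\theta,\mu):\|\theta-\theta_i^J\|\le\sqrt{r_k},\ |\mu-\mu_J|\le\sqrt{r_k}\}.$$
The set $B=\{0\}\cup\bigcup_xD_x$ is connected and satisfies $Q_{L_{k+1}}\subset B\subset Q_{2L_{k+1}}$. Throughout $\mathcal R$, every site of $B\setminus\{0\}$ is $m_k$-good in $B$, with a good set of diameter at most $4L_k$.

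*Step 2: The block has at most one addition energy in $\mathcal R$.* Suppose that $(\theta,\mu_N(B,\theta))\in\mathcal R$. Corollary 5(iii) and Lemma 6, with $S=\{0\}$, give
$$\varphi_N(z)^2\le\varphi_N(0)^2e^{-2m_*|z|}\le C_0e^{-2m_*|z|}.$$
By Corollary 5(iv), the sum $\sum_{z\ne0}|\delta_N(z)|$ is at most the right side of (8). Recall that $\sum_z\delta_N(z)=1$ and $\partial_\theta\mu_N=\sum_zv'(\theta+z\cdot\alpha)\delta_N(z)$. We conclude that
$$\delta_N(0)\ge\tfrac34,\qquad|\partial_\theta\mu_N-s_i|\le\kappa.\tag{9}$$

Suppose that $(\theta,\mu_N)$ and $(\theta,\mu_{N+1})$ both lie in $\mathcal R$. Then (9) gives
$$\gamma_{N+1}(0,0)-\gamma_{N-1}(0,0)\ge\tfrac32.$$
However, Theorem 2(ii) bounds this difference by $1+Ct$, a contradiction for small $t$. By Lemma 4(ii), for each $\theta$ there is therefore at most one $N$ with $(\theta,\mu_N)\in\mathcal R$.

*Step 3: The new phases.* Consider the smaller rectangle
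$$\mathcal R'=\{(\theta,\mu):\|\theta-\theta_i^J\|\le2br_k,\ |\mu-\mu_J|\le r_k\}.$$
Suppose that the graph of some $\theta\mapsto\mu_N(B,\theta)$ meets $\mathcal R'$. By (9), it stays in $\mathcal R$ over the whole $\theta$-range of $\mathcal R'$. We call this function $\varepsilon_i$ and extend it linearly, with slope $s_i$, to $\mathbb R$. If no such graph meets $\mathcal R'$, we put $\varepsilon_i(\theta)=\mu_J+s_i(\theta-\theta_i^J)$.

In either case $|\varepsilon_i'-s_i|\le\kappa$. By Step 2,
$$(\theta,\mu)\in\mathcal R'\ \text{ and }\ \mu\in\Sigma(B,\theta)\quad\Longrightarrow\quad\mu=\varepsilon_i(\theta).\tag{10}$$

Subdivide $J$ into intervals $J'$ of generation $k+1$, and set $\theta_i^{J'}=\varepsilon_i^{-1}(\mu_{J'})$. Then $|\theta_i^{J'}-\theta_i^J|\le Cr_k$. For large $L_0$, all the squares $\mathcal R$ thus lie in $T_i\times[\mu_*-2\eta,\mu_*+2\eta]$, as was used in Step 2.

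*Step 4: Proof of $(A_{k+1})$.* Let $\bar\theta$ and $\varrho$ be as in $(A_{k+1})$ for $J'$. Note that $\varrho\le r_k/4$. If $\operatorname{dist}(\bar\theta,\Theta_J)\ge br_k$, the set given by $(A_k)$ with radius $r_k$ has the required property.

Otherwise $\|\bar\theta-\theta_i^J\|<br_k$ for some $i$, and we take the corresponding block $B$. For $\|\theta-\bar\theta\|\le\varrho$ and $|\mu-\mu_{J'}|\le\varrho$,
$$|\varepsilon_i(\theta)-\mu|\ge\tfrac12|s_i|(b-1)\varrho-\varrho\ge r_{k+1}.$$
By (10), $\operatorname{dist}(\mu,\Sigma(B,\theta))\ge r_{k+1}$, so $g_B\le C/r_{k+1}$.

Apply Corollary 5(ii) and Lemma 6 to $g_B(\cdot,0)$, with $S=Q_{4L_k}$. This gives
$$g_B(u,0)\le Cr_{k+1}^{-1}e^{-m_k(|u|-4L_k)}.$$
Since $|w|>L_{k+1}$ for $w\notin B$,
$$\sum_{w\notin B}W_B(0,w)\,e^{m_{k+1}|w|}\le CL_{k+1}^d\exp\big(L_k+5m_0L_k-L_k^{3/2}\big)\le\tfrac12 .$$
So the origin is $m_{k+1}$-good in $B$. The other sites are good by Step 1. Hence $B$ is $m_{k+1}$-insulating, and $(A_{k+1})$ holds.

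**Part II: The discarded intervals.** For $i=j$, condition $(B_k)$ follows from (1) when $L_0$ is large. For $i\ne j$, the difference $\theta_i^J-\theta_j^J$ is a function of $\mu_J$ on the parent interval (on $I$ if $k=0$). This function is monotone, and its slope has modulus between $\kappa$ and $C$.

Each triple $(i,j,x)$ therefore causes intervals of total length at most $C\sqrt{r_k}$ to be discarded from a given parent. With $r_{-1}=1$, the total length discarded in generation $k$ is at most
$$\lambda_k=CL_{k+1}^d\,\frac{\sqrt{r_k}}{r_{k-1}}.$$

Next we claim that every interval $J$ of generation $k$, kept or not, satisfies
$$\nu_t(J)\le CL_k^d\,|J|.\tag{11}$$
Call a site $z$ *singular* if $\operatorname{dist}(\theta+z\cdot\alpha,\Theta_J)<br_k$. Let $\Lambda$ be a large cube. Consider a site $y$ such that $Q_{11L_k}(y)\subset\Lambda$ and $Q_{9L_k}(y)$ contains no singular site.

Let $D$ be the union of the sets that $(A_k)$, with $\varrho=r_k$, provides for the sites of $Q_{9L_k}(y)$. This set is $m_*$-insulating for $|\mu-\mu_J|\le r_k$, so it has no addition energy in that window. For $|\mu-\mu_J|\le3r_k/4$, its ground state is thus independent of $\mu$, and $g_D\le C/r_k$.

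Let $u\in D$ be adjacent to the complement of $D$. Corollary 5(ii) and Lemma 6, with $S=D\cap Q_{4L_k}(u)$, give
$$g_D(y,u)\le Cr_k^{-1}e^{-5m_*L_k}.$$
By Corollary 5(i) with $\tau\to0-$, the values of $\langle n_y\rangle$ in $\Lambda$ and in $D$ differ by at most $r_k$. So $\langle n_y\rangle$ in $\Lambda$ changes by at most $2r_k$ as $\mu$ moves from $\mu_J-3r_k/4$ to $\mu_J+3r_k/4$.

By equidistribution, the remaining sites $y$ form a fraction at most $CL_k^dr_k+o(1)$ of $\Lambda$, and each has $\langle n_y\rangle\le C_0$. The density therefore changes by at most $CL_k^dr_k+o(1)$ across this window. Convexity of the pressure gives (11).

Let $\mathcal M$ be the set of points that lie in a kept (closed) interval of every generation. Then
$$|I\setminus\mathcal M|+\nu_t(I\setminus\mathcal M)\le C\sum_{k\ge0}L_k^d\lambda_k .$$
The right side tends to zero as $L_0\to\infty$. We fix $L_0$ so that it is at most $\epsilon$.

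**Part III: Decay.** For $R<20L_0$, the bound (7) follows from (3) with a suitable $C_\epsilon$. Otherwise choose $k$ with $20L_k\le R\le20L_{k+1}$, and a kept interval $J\ni\mu$ of generation $k$. Consider any chemical potential within $r_k/2$ of $\mu$.

By $(B_k)$, two distinct singular sites are more than $40L_{k+1}$ apart. Hence at least one of the disjoint cubes $Q_{R/3}(x)$ and $Q_{R/3}(y)$ contains no singular site. By symmetry we may assume that it is the first.

By $(A_k)$, every site of $Q_{R/3}(x)$ has a good set that lies in $\Lambda$ and does not contain $y$. By Corollary 5(i), Lemma 6 applies to
$$f(z)=\sup_\tau G_\Lambda(z,y;\tau),\qquad S=\Lambda\setminus Q_{R/3}(x).$$
Together with (3), this gives $\gamma_N(x,y)\le Ce^{-m_*R/3}\le Ce^{-R}$. ∎

No phase $\theta$ has to be excluded in Theorem 8. Resonant sites do occur on every scale, but they are so far apart that both ends of a correlation cannot be close to one.

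## 7. Main results II: The Bose glass at fixed density

Exponential decay alone would also be compatible with a Mott insulator. However, Theorem 8 controls the measure $\nu_t$, which gives no weight to the Mott plateaus. This leads to our main result.

**Theorem 9 (Bose glass).** *Let $d\ge1$, and let $U,v,\alpha$ be as in Section 2. For all $\rho_{\max},\epsilon>0$ there is $t_0>0$ with the following property. For each $0<t<t_0$ there is a set $\mathcal D\subset(0,\rho_{\max})$ of Lebesgue measure at least $\rho_{\max}-\epsilon$ such that the following holds. Let $\rho\in\mathcal D$ and $\theta\in\mathbb T$, and let $\Psi_N$ be the $N$-particle ground state of $H^\theta_{Q_\ell}$, where $N/|Q_\ell|\to\rho$.*

*(i) The one-particle density matrix decays exponentially. For some $C'<\infty$ and all $x,y\in\mathbb Z^d$,*
$$\limsup_{\ell\to\infty}\gamma_N(x,y)\le C'e^{-|x-y|}.$$

*(ii) No one-particle state is macroscopically occupied, that is,*
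$$\lim_{\ell\to\infty}\frac{\|\gamma_N\|}N=0 .$$

*(iii) The system is gapless and compressible. More precisely,*
$$\lim_{\ell\to\infty}\,(E_{N+1}+E_{N-1}-2E_N)=0,$$
*and the inverse compressibility $\mu_t'(\rho)$ exists and is finite.*

*Proof.* Let $\nu_0=p_0''$, and choose $\bar\mu$ with $p_0'(\bar\mu)=\rho_{\max}+1$. The measure $\nu_0$ has no atoms and is supported on chemical potentials that have a resonance. Thus $\nu_0$-almost every point is the centre of an interval as in Theorem 8.

Choose finitely many such intervals $I_1,\dots,I_n$ that cover $(-\infty,\bar\mu]$ up to a set of $\nu_0$-measure less than $\epsilon/2$. By Lemma 7(ii), the same is true of $\nu_t$ for small $t$, and also $\mu_t(\rho_{\max})\le\bar\mu$. Apply Theorem 8 to each $I_j$ with $\epsilon/(2n)$, and let $\mathcal M$ be the union of the resulting sets.

Let $\mathcal D$ be the set of $\rho\in(0,\rho_{\max})$ such that $\mu_t(\rho)\in\mathcal M$ and $\mu_t$ is differentiable at $\rho$. A monotone function is differentiable almost everywhere. Hence Lemma 7(i) gives $|\mathcal D|\ge\rho_{\max}-\epsilon$.

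Let $\rho\in\mathcal D$. By Lemma 7(iii), both $\mu_N$ and $\mu_{N+1}$ converge to $\mu_t(\rho)$. This proves (iii).

The state $\Psi_N$ is a ground state of $K$ at chemical potential $\mu_N$. Fix $R$. For large $\ell$, the last sentence of Theorem 8 shows that (7) holds for all $|x-y|\le R$, provided $x$ and $y$ are farther than $R$ from the boundary. This proves (i).

For (ii), partition $Q_\ell$ into cubes $Q$ of side $R$, allowing smaller pieces at the boundary. Let $\gamma_Q$ be the restriction of $\gamma_N$ to $Q$, and let $f$ be a normalized one-particle state. Since $\gamma_N$ is a positive operator,
$$\langle f,\gamma_Nf\rangle\le\Big(\sum_Q\|\gamma_Q\|^{1/2}\,\|1_Qf\|\Big)^2\le\sum_Q\|\gamma_Q\| .$$
For the interior cubes, (7) and the Schur test bound $\|\gamma_Q\|$ by a constant $C''$ independent of $R$. The pieces near the boundary contribute $o(|Q_\ell|)$, by Theorem 2(i). Therefore
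$$\limsup_{\ell\to\infty}\frac{\|\gamma_N\|}N\le\frac{C''}{\rho R^d},$$
and $R$ is arbitrary. ∎

### 7.1. Examples

**Example 10.** Let $d=1$, $v(\theta)=\lambda\cos2\pi\theta$ with $\lambda>0$, and $\alpha=(\sqrt5-1)/2$. This is the model used for bichromatic optical lattices. At $U=0$, all $N$ particles occupy the lowest one-particle eigenstate. For every $U>0$ and small $t$, Theorem 9 gives a Bose glass at most densities. In one dimension the main content is (i) together with (iii), since a superfluid is expected to have power-law correlations and no condensate.

**Example 11.** Let $d\ge2$ and take the same $v$. Almost every $\alpha\in\mathbb R^d$ satisfies (1). The model then describes a cubic lattice with one additional standing wave in a generic direction. Here no reduction to fermions is available, and (ii) excludes condensation into any one-particle state, however extended.

## 8. Final remarks

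We first compare our results with the two closest papers. In [BKPS26], the interaction depends on $N$, and absence of condensation is shown for sufficiently localized states. Theorem 2(i) is the lattice counterpart of that statement. In Theorem 9, the interaction is fixed and all one-particle states are covered. Our energy comparison enters decisively in Step 2. Without it, a block could have two nearby addition energies whose resonant phases differ by some $x\cdot\alpha$, and our selection of $\mu$ would not separate them.

In [Mas15, Mas17], the particles are fermions on a chain, and the proof is an expansion in both the hopping and the interaction. Our argument uses no expansion in $U$ and works in every dimension. On the other hand, it relies on bosonic statistics, on the sign of the hopping, and on the interaction being on-site.

Several questions remain open. At fixed $t$, we exclude a set of densities of small positive measure, which includes those near double resonances. We do not decide whether a superfluid can occur there. Our induction also uses a single phase $\theta\in\mathbb T$, so it does not cover quasicrystals such as the one in [Yu24]. Finally, we make no statement about the superfluid stiffness or about highly excited states.

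## References

[AA80] S. Aubry and G. André, *Analyticity breaking and Anderson localization in incommensurate lattices*, Ann. Israel Phys. Soc. **3** (1980), 133–164.

[ALSSY04] M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej, and J. Yngvason, *Bose–Einstein quantum phase transition in an optical lattice model*, Phys. Rev. A **70** (2004), 023612.

[BG17] S. Bravyi and D. Gosset, *Polynomial-time classical simulation of quantum ferromagnets*, Phys. Rev. Lett. **119** (2017), 100503.

[BK19] J. Bourgain and I. Kachkovskiy, *Anderson localization for two interacting quasiperiodic particles*, Geom. Funct. Anal. **29** (2019), 3–43.

[BKPS26] C. Boccato, J. Kerner, M. Pechmann, and W. Spitzer, *Existence and absence of Bose–Einstein condensation in the interacting random Kac–Luttinger model*, arXiv preprint, June 2026.

[CD93] V. A. Chulaevsky and E. I. Dinaburg, *Methods of KAM-theory for long-range quasi-periodic operators on $\mathbb Z^\nu$. Pure point spectrum*, Commun. Math. Phys. **153** (1993), 559–577.

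[DEr14] C. D'Errico et al., *Observation of a disordered bosonic insulator from weak to strong interactions*, Phys. Rev. Lett. **113** (2014), 095301.

[Fal07] L. Fallani, J. E. Lye, V. Guarrera, C. Fort, and M. Inguscio, *Ultracold atoms in a disordered crystal of light: Towards a Bose glass*, Phys. Rev. Lett. **98** (2007), 130404.

[FFU06] R. Fernández, J. Fröhlich, and D. Ueltschi, *Mott transition in lattice boson models*, Commun. Math. Phys. **266** (2006), 777–795.

[FSW90] J. Fröhlich, T. Spencer, and P. Wittwer, *Localization for a class of one dimensional quasi-periodic Schrödinger operators*, Commun. Math. Phys. **132** (1990), 5–25.

[FWGF89] M. P. A. Fisher, P. B. Weichman, G. Grinstein, and D. S. Fisher, *Boson localization and the superfluid-insulator transition*, Phys. Rev. B **40** (1989), 546–570.

[Jit99] S. Jitomirskaya, *Metal-insulator transition for the almost Mathieu operator*, Ann. of Math. **150** (1999), 1159–1175.

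[JK93] S. Jitomirskaya and A. Klein, *Ising model in a quasiperiodic transverse field, percolation, and contact processes in quasiperiodic environments*, J. Stat. Phys. **73** (1993), 319–344.

[KP90] A. Klein and J. F. Perez, *Localization in the ground-state of the one dimensional X–Y model with a random transverse field*, Commun. Math. Phys. **128** (1990), 99–108.

[KRS96] C. Kenyon, D. Randall, and A. Sinclair, *Approximating the number of monomer-dimer coverings of a lattice*, J. Stat. Phys. **83** (1996), 637–659.

[Lie80] E. H. Lieb, *A refinement of Simon's correlation inequality*, Commun. Math. Phys. **77** (1980), 127–135.

[Mas15] V. Mastropietro, *Localization of interacting fermions in the Aubry–André model*, Phys. Rev. Lett. **115** (2015), 180401.

[Mas17] V. Mastropietro, *Localization in interacting fermionic chains with quasi-random disorder*, Commun. Math. Phys. **351** (2017), 283–309.

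[Mav16] R. Mavi, *Localization for the Ising model in a transverse field with generic aperiodic disorder*, arXiv:1605.06514.

[Ros08] T. Roscilde, *Bosons in one-dimensional incommensurate superlattices*, Phys. Rev. A **77** (2008), 063605.

[Rou08] G. Roux et al., *Quasiperiodic Bose–Hubbard model and localization in one-dimensional cold atomic gases*, Phys. Rev. A **78** (2008), 023628.

[SeW16] R. Seiringer and S. Warzel, *Decay of correlations and absence of superfluidity in the disordered Tonks–Girardeau gas*, New J. Phys. **18** (2016), 035002.

[SG73] B. Simon and R. B. Griffiths, *The $(\phi^4)_2$ field theory as a classical Ising model*, Commun. Math. Phys. **33** (1973), 145–164.

[Sim80] B. Simon, *Correlation inequalities and the decay of correlations in ferromagnets*, Commun. Math. Phys. **77** (1980), 111–126.

[Sin87] Ya. G. Sinai, *Anderson localization for one-dimensional difference Schrödinger operator with quasiperiodic potential*, J. Stat. Phys. **46** (1987), 861–909.

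[SiW16] R. Sims and S. Warzel, *Decay of determinantal and Pfaffian correlation functionals in one-dimensional lattices*, Commun. Math. Phys. **347** (2016), 903–931.

[Yu24] J.-C. Yu, S. Bhave, L. Reeve, B. Song, and U. Schneider, *Observing the two-dimensional Bose glass in an optical quasicrystal*, Nature **633** (2024), 338–343.
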